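\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}\newcommand{\iu}{\mathrm i}\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}\newcommand{\bG}{\mathbf G}
\newcommand{\bu}{\mathbf u}\newcommand{\be}{\mathbf e}\newcommand{\bh}{\mathbf h}
\newcommand{\su}{\mathsf u}\newcommand{\sq}{\mathsf q}\newcommand{\sK}{\mathsf K}
\newcommand{\fm}{\mathfrak m}\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}\newcommand{\fp}{\mathfrak p}
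\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cF}{\mathcal F}
\newcommand{\Eloc}{E_{\mathrm{loc}}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Eigenvector statistics of L\'evy matrices beyond the mobility edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study eigenvectors of $N\times N$ L\'evy matrices with tail index $\alpha\in(0,1)$, at any energy $E$ beyond the outermost mobility edge. We prove that a typical entry of such an eigenvector has order $N^{-1/s(E)}$, for an explicit exponent $s(E)\in(\alpha,1)$ that tends to $1$ at the mobility edge. After rescaling, the entry converges to a mixture of symmetric $s(E)$-stable laws. We deduce this from a result on the resolvent at $E$: off its diagonal, it is asymptotically a L\'evy matrix with the new index $s(E)$, whose rows and columns are weighted by martingale limits of a branching random walk. We also obtain the full multifractal spectrum of the localized eigenvectors. It has the form predicted for Anderson insulators on random graphs, and it differs from the perturbative prediction for L\'evy matrices.
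\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A delocalized eigenvector of a large random matrix has entries of order $N^{-1/2}$. The law of a rescaled entry is known in many models, notably through the work of Bourgade and Yau on Wigner matrices \cite{BY}. A localized eigenvector carries most of its mass on boundedly many coordinates, and far less is known about the remaining ones. They are of particular interest in mean-field and tree-like models. There two typical vertices are at most a logarithmic distance apart, so a typical entry should be a power of $N$. The physics literature on Anderson localization on trees and random graphs \cite{DAKS,TM,GM} predicts the multifractal behavior
\begin{equation}\label{e:pred}
\sum_{j}|u(j)|^{2q}\approx N^{\max\{0,\,1-q/q_*\}} .
\end{equation}
The threshold $q_*$ should vary continuously in the localized phase and reach $1/2$ at the Anderson transition, with a square root singularity. In \cite{GM} it is interpreted as a second critical localization length and related to many-body localization.

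L\'evy matrices, introduced by Cizeau and Bouchaud \cite{CB}, are a natural setting for this question. They are symmetric matrices with independent entries in the domain of attraction of an $\alpha$-stable law. Their global spectrum was determined in \cite{BAG,BCC}. For $\alpha<1$, the works \cite{CB,TBT} predicted a mobility edge that separates delocalized eigenvectors at small energies from localized ones at large energies. Delocalization at small energies was shown in \cite{BG17,ALY}. In that regime Aggarwal, Lopatto, and Marcinek \cite{ALM} found that $N^{1/2}u(j)$ converges in moments to a Gaussian with a random variance.

Less is known on the other side of the transition. Bordenave and Guionnet \cite{BG13} proved a partial form of localization for $\alpha<2/3$ and large energies. Aggarwal, Bordenave, and Lopatto \cite{ABL} proved localization at all energies beyond the largest solution $\Eloc$ of the mobility edge equation of \cite{TBT}. Their notion of localization concerns averages over a spectral window that shrinks only after $N$ has tended to infinity, so it does not see the size of a typical entry. Using perturbation theory, Monthus \cite{Mon} predicted that this size is $N^{-1/\alpha}$ at every finite energy, so that $q_*=\alpha/2$. We are not aware of a previous proof of \eqref{e:pred} for these matrices, or of a prediction for the law of an entry.

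In this paper we prove the following statements, for every $\alpha\in(0,1)$ and $|E|>\Eloc$. They involve an explicit exponent $s=s(E)\in(\alpha,1)$.
\begin{enumerate}
\item The entries of $\bG=(\bH-E)^{-1}$ satisfy $N^{1/s}G_{ij}\to(\fc W_iW_j)^{1/s}Z_{ij}$ jointly in law. Here $\fc>0$ is a constant, the $Z_{ij}$ are independent symmetric $s$-stable variables, and the $W_i$ are independent copies of a martingale limit.
\item For an eigenvector with eigenvalue at $E$, we have $N^{1/s}u(j)\to(\fc\,\cV W_j)^{1/s}Z_j$ jointly in law, where the random factor $\cV$ is common to all entries.
\item The prediction \eqref{e:pred} holds with $q_*=s(E)/2$, and for $q<q_*$ the normalized sum has a limit law. In particular, individual eigenvectors are localized on boundedly many sites.
\end{enumerate}

These statements differ from those of \cite{ALM} in three ways. The scale of an entry depends on the energy, the limit law has infinite mean, and different entries of one eigenvector are coupled. They also show that $q_*>\alpha/2$ at every finite energy. The reason is that $G_{ij}$ is dominated by a few paths from $i$ to $j$ of length comparable to $\log N$, which perturbation theory of fixed order does not see. Finally, the first statement gives a simple picture of the transition. Passing from $\bH$ to its resolvent raises the tail index from $\alpha$ to $s(E)$, and $\Eloc$ is the energy at which the new index reaches $1$.

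The proof has four steps.

1. We prove fractional moment bounds for the finite matrix at spectral parameters with imaginary part $N^{-1+\eps}$, for all exponents above $s$. The method is that of Aizenman and Molchanov \cite{AM}. On trees its transfer operator goes back to \cite{AAT}; see also \cite{AW}, and \cite{TBT,ABL} for L\'evy matrices. At finite $N$ this operator depends on the empirical law of the diagonal resolvent entries. We control the bounds and this law together, by a descent in the spectral scale.

2. We find the exact tail of $G_{ij}$ at the scale $N^{-1/s}$. We build the matrix one row at a time along a size-biased path, in the spirit of the spine constructions of \cite{LPP}. We then apply the renewal theorem and show that a large value comes from a single path.

3. We show that every limit of the array $(N^{1/s}G_{ij})$ solves a cavity equation, and we solve it. Stable mixtures are familiar as fixed points of smoothing transforms \cite{DL,AlM}, and we use ideas from that theory. The symmetry $G_{ij}=G_{ji}$ forces the product form $W_iW_j$. The second step determines the remaining constant.

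4. We pass to real energies and to eigenvectors. The homogeneity of the eigenvalues in the matrix entries yields a Kac--Rice formula in which an eigenvector appears as a combination of two columns of the resolvent. It also yields a Wegner estimate; homogeneity was used for this purpose in \cite{Klopp}.

Section \ref{s:results} states the results, and Section \ref{s:proofs} derives them from six propositions. Section \ref{s:prelim} analyzes the addition of one row. Sections \ref{s:fm}, \ref{s:tail}, \ref{s:real}, and \ref{s:limit} prove the propositions. Appendix \ref{s:tree} treats the branching random walk.

\section{Results}\label{s:results}

\subsection{Definitions}

Fix $\alpha\in(0,1)$. We write $x_\pm=\max\{\pm x,0\}$ and $\mathbb H=\{z:\Im z>0\}$.

\begin{defn}
Let $\fp$ be a bounded, even probability density such that, for some $\delta_0>0$,
\[
\fp(x)=\tfrac\alpha2|x|^{-1-\alpha}\big(1+O(|x|^{-\delta_0})\big)\qquad\text{as }|x|\to\infty .
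\]
An \emph{$\alpha$-L\'evy matrix} is a symmetric $N\times N$ matrix $\bH$ whose entries $(H_{ij})_{i\le j}$ are independent with density $\fp_N(x)=N^{1/\alpha}\fp(N^{1/\alpha}x)$. Its eigenvalues are denoted by $\lambda_k$, and corresponding unit eigenvectors by $\bu_k$.
\end{defn}

This includes symmetric stable and Pareto entries. Since $-\bH$ has the same law as $\bH$, we consider only energies $E>0$.

Let $\{\xi_k\}$ be a Poisson process on $(0,\infty)$ with intensity $\frac\alpha2x^{-1-\alpha/2}dx$. By \cite{BCC}, for fixed $z\in\mathbb H$ the entry $(\bH-z)^{-1}_{11}$ converges in law to a variable $R_\star(z)$ satisfying
\begin{equation}\label{e:rde}
R_\star\overset d=-\Big(z+\sum_k\xi_kR_k\Big)^{-1},
\end{equation}
where the $R_k$ are independent copies of $R_\star$. Following \cite{ABL}, define real numbers $a_\pm=a_\pm(E)$ by
\[
\lim_{\eta\downarrow0}\E\big(-\iu R_\star(E+\iu\eta)\big)^{\alpha/2}=e^{-\iu\pi\alpha/4}a_++e^{\iu\pi\alpha/4}a_- .
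\]
Let $S_\pm$ be independent copies of $\sum_k\xi_k$, and set
\begin{equation}\label{e:X}
X=E+a_+^{2/\alpha}S_+-a_-^{2/\alpha}S_-,\qquad R=-1/X .
\end{equation}
By \cite{ABL}, the $a_\pm$ are continuous in $E$ and satisfy $a_\pm=\E R_\pm^{\alpha/2}$. Thus $R$ is a real solution of \eqref{e:rde} with $z=E$.

For $t\in(\alpha,2-\alpha)$ and $\sigma,\sigma'\in\{+,-\}$, let
\begin{equation}\label{e:K}
\sK_{\sigma\sigma'}(t)=\frac\alpha2\int_0^\infty y^{(t-\alpha)/2-1}\,\E\Big[|X+\sigma y|^{-(t+\alpha)/2}\one\{\sigma'(X+\sigma y)<0\}\Big]dy .
\end{equation}
Set $b_\pm=\E R_\pm^\alpha$, $t'=(t-\alpha)/2$, and $t''=1-(t+\alpha)/2$. Substituting $y=|X|y'$ gives, in terms of the beta function,
\begin{equation}\label{e:beta}
\sK_{\sigma\sigma}(t)=\tfrac\alpha2b_\sigma\mathrm B(t',t''),\qquad \sK_{\sigma,-\sigma}(t)=\tfrac\alpha2\big(b_{-\sigma}\mathrm B(t',\alpha)+b_\sigma\mathrm B(t'',\alpha)\big).
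\end{equation}
Let $\lambda(t)=\lambda(E,t)$ be the Perron eigenvalue of $\sK(t)$. At $t=1$, the characteristic equation of $\sK$ is the quadratic equation that defines the mobility edge in \cite{TBT} and \cite[(1.1)]{ABL}. We use the following result.

\begin{lem}[\cite{ABL}]\label{l:abl}
The equation $\lambda(E,1)=1$ has a largest solution $\Eloc>0$. For $E>\Eloc$ we have $\lambda(E,1)<1$, and $R_\star(E+\iu\eta)$ converges in law to $R$ as $\eta\downarrow0$.
\end{lem}

The point $\Eloc$ is predicted to be the only positive solution. This is proved in \cite{ABL} for $\alpha$ near $0$ or $1$.

The function $\log\lambda(t)$ is analytic and convex. By \eqref{e:beta} it is symmetric about $t=1$ and tends to infinity as $t\downarrow\alpha$. So $\lambda'<0$ on $(\alpha,1)$, and we may make the following definition.

\begin{defn}
For $E>\Eloc$, let $s=s(E)$ be the unique solution in $(\alpha,1)$ of $\lambda(E,s)=1$.
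\end{defn}

Next we define the weights in our limit laws. Consider the Poisson weighted infinite tree with root $\varnothing$. The weights $h_w$ of the edges from a vertex to its children $w$ form a Poisson process with intensity $\frac\alpha2|x|^{-1-\alpha}dx$, independently for different vertices. By Kolmogorov's extension theorem there are variables $R_v$ with
\[
R_v=-\Big(E+\sum_{w\text{ child of }v}h_w^2R_w\Big)^{-1},
\]
such that, for each $n$, the $(R_v)_{|v|=n}$ are independent copies of $R$ and independent of $(h_w)_{|w|\le n}$.

\begin{defn}\label{d:W}
Let $A_v=|R_\varnothing|\prod_w|h_wR_w|$, where the product is over the vertices $w\ne\varnothing$ on the path from $\varnothing$ to $v$. Let $(a_+e_+,a_-e_-)$ be a positive left eigenvector of $\sK(s)$. Define
\[
D=\sum_vA_v^2,\qquad W=\lim_{n\to\infty}\sum_{|v|=n}A_v^s|R_v|^{-s/2}e_{\sgn R_v},
\]
where $e_\pm$ are normalized so that $\E W=1$. We write $(R,D,W)$ for $(R_\varnothing,D,W)$.
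\end{defn}

Lemma \ref{l:tree} shows that $D$ and $W$ are finite and positive, and that $a_->a_+>0$.

\subsection{Results}

Below, $(R_i,D_i,W_i)$ are independent copies of $(R,D,W)$. The variables $Z_{ij}$ and $Z_j$ have characteristic function $e^{-|y|^s}$, and they are independent of each other and of everything else.

\begin{thm}\label{t:res}
Let $\alpha\in(0,1)$ and $E>\Eloc$. There is a constant $\fc=\fc(\alpha,E)>0$ such that the following holds. Let $E_N$ be real numbers with $|E_N-E|\le N^{-c}$ for some $c>0$, and let $\bG=(\bH-E_N)^{-1}$. For each fixed $m$,
\[
\Big(\big(G_{ii},\|\bG\be_i\|_2^2\big)_{i\le m},\big(N^{1/s}G_{ij}\big)_{i<j\le m}\Big)\longrightarrow\Big((R_i,D_i)_{i\le m},\big((\fc W_iW_j)^{1/s}Z_{ij}\big)_{i<j\le m}\Big)
\]
in law as $N\to\infty$.
\end{thm}

For an interval $I$, a \emph{typical eigenvector in $I$} is a random unit vector $\bu$ with law
\[
\E F(\bu)=\frac{\E\sum_{\lambda_k\in I}F(\pm\bu_k)}{\E\,\#\{k:\lambda_k\in I\}},
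\]
where the sign is chosen uniformly at random. Define
\[
\cV_{12}=\frac{W_1|R_1|^{-s/2}+W_2|R_2|^{-s/2}}{\big(D_1/|R_1|+D_2/|R_2|\big)^{s/2}},
\]
and let $\cV$ be a random variable, independent of everything else, with
\begin{equation}\label{e:V}
\E f(\cV)=\frac1{a_-^2-a_+^2}\,\E\Big[\Big((R_1)_-^{\alpha/2}(R_2)_-^{\alpha/2}-(R_1)_+^{\alpha/2}(R_2)_+^{\alpha/2}\Big)f(\cV_{12})\Big].
\end{equation}
That this defines a probability law is part of the next theorem.

\begin{thm}\label{t:vec}
Let $\alpha\in(0,1)$ and $E>\Eloc$. Let $I_N\subset[E-N^{-c},E+N^{-c}]$ be intervals of any positive length, for some $c>0$. Then
\[
\frac{\E\,\#\{k:\lambda_k\in I_N\}}{N|I_N|}\longrightarrow\frac{\alpha(a_-^2-a_+^2)}{2E}.
\]
If $\bu$ is a typical eigenvector in $I_N$, then for each fixed $m$,
\[
N^{1/s}\big(u(1),\dots,u(m)\big)\longrightarrow\big((\fc\,\cV W_j)^{1/s}Z_j\big)_{j\le m}\qquad\text{in law.}
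\]
\end{thm}

\begin{cor}\label{c:mf}
Let $\bu$ be as in Theorem \ref{t:vec}. If $0<q<s$, then
\[
N^{q/s-1}\sum_j|u(j)|^q\longrightarrow(\fc\,\cV)^{q/s}\,\E W^{q/s}\,\E|Z_1|^q\qquad\text{in law.}
\]
If $q>s$, then $\sum_j|u(j)|^q$ and its reciprocal are tight. Hence \eqref{e:pred} holds for all $q>0$ with $q_*=s(E)/2$, up to a factor $N^{o(1)}$ in probability.
\end{cor}

\begin{rmk}
The function $\lambda(E,\cdot)$ is symmetric about $1$ and strictly convex, and it depends continuously on $E$. So $1-s(E)$ is comparable to $(1-\lambda(E,1))^{1/2}$ as $E\downarrow\Eloc$. In the variable $1-\lambda(E,1)$, this is the square root singularity of $q_*$ predicted in \cite{GM}. We do not treat the energy $\Eloc$ itself.
\end{rmk}

\section{Proofs of main results}\label{s:proofs}

\subsection{Notation}

We fix $E$ and $E_N$ as in Theorem \ref{t:res}. Constants $C,c>0$ may depend on $\fp$, on $E$, on the rate at which $E_N\to E$, and on the exponents in use. We write $A\lesssim B$ for $|A|\le CB$, and take $N$ large. An event holds \emph{with high probability} if its probability tends to $1$. The letters $p$ and $t$ denote exponents with $\alpha<p<s<t<1$. Set
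\[
\Theta(y)=\min\{|y|^p,|y|^t\},\qquad \fm(\mathbf v)=\frac1N\sum_l|N^{1/s}v_l|^p,\qquad I(f)=\int_0^\infty f(y)y^{-1-s}dy .
\]
Both $\Theta$ and $\fm$ are subadditive, and $I(\Theta)<\infty$.

Let $\ell=\lceil\log^2N\rceil$ and $\ell'=\lceil\log^3N\rceil$. A \emph{minor} is a principal submatrix of $\bH$ with at most $\ell'$ indices deleted. For a matrix $\bM$ we write $\bG=(\bM-z)^{-1}$. A superscript $(T)$ indicates deletion of the indices in $T$, and resolvents are padded with zeros at deleted indices.

Fix $\beta\in(s/2,1/2)$. For $z\in\mathbb H$ with $\Im z=\eta$, define
\begin{equation}\label{e:Delta}
\begin{split}
\Delta(\bM,z)={}&\sum_\pm\Big|\frac1N\sum_k(\Re G_{kk})_\pm^{\alpha/2}-a_\pm\Big|+\frac1N\sum_k(\Im G_{kk})^\beta\\
&+\Big(\frac1N\sum_k|G_{kk}|^\beta-\E|R|^\beta-1\Big)_++|z-E|+\frac1{N\eta}.
\end{split}
\end{equation}
Let $(v_+,v_-)$ be a positive right eigenvector of $\sK(t)$, and for $r\in\overline{\mathbb H}\setminus\{0\}$ set
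\[
V_t(r)=v_+^{1-\arg r/\pi}v_-^{\arg r/\pi}.
\]
We define $V_s$ in the same way, and set $\omega(r)=|r|^{\alpha/2}V_s(r)$.

\subsection{Fractional moments}

The next two propositions are proved in Section \ref{s:fm}.

\begin{prop}\label{p:fm}
For each $t\in(s,1)$ there is $\kappa_t>0$ such that the following holds. Let $\eps>0$, $\theta\in[\frac{t+\alpha}2,1)$, and $\Im z\ge N^{-1+\eps}$. For every minor $\bM$ and index $i$,
\[
\E\Big[\one\{\Delta(\bM,z)\le\kappa_t\}\,|G_{ii}|^{\theta-t}\sum_j|G_{ij}|^t\Big]\lesssim1 .
\]
\end{prop}

\begin{prop}\label{p:law}
For each $\eps>0$ there is $c>0$ such that, with high probability, $\Delta(\bH,E_N+\iu\eta)\le N^{-c}$ for all $\eta\in[N^{-1+\eps},N^{-1/8}]$.
\end{prop}

We call such points $z=E_N+\iu\eta$ \emph{admissible}. For admissible $z$, a matrix $\bM$ is \emph{good} if $\Delta(\bM,z)\le N^{-c}$, with $c$ sufficiently small. Let $\Omega$ be the event that $\bH$ is good. By \eqref{e:stab} below, adding or deleting $O(\ell')$ indices preserves goodness, up to a change of $c$.

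\subsection{Tail asymptotics}

For admissible $z$, set $\Psi_{ij}=N^{1/s}G_{ij}$ and
\[
\mathcal T_M(f)=\omega(G_{11})\,f\Big(\frac{|\Psi_{12}|}{M|G_{11}|^{1/2}}\Big).
\]
The following proposition is proved in Section \ref{s:tail}.

\begin{prop}\label{p:tail}
There is $c_*=c_*(\alpha,E)>0$ such that the following holds for admissible $z$.
\begin{enumerate}
\item We have $\E[\one_\Omega\Theta(\Psi_{12})]\lesssim1$, and the same holds for every minor. For each $M>0$,
\[
\limsup_{N\to\infty}M^s\,\E[\one_\Omega\mathcal T_M(\Theta)]\le c_*I(\Theta).
\]
\item Let $f\ge0$ be Lipschitz with compact support in $(0,\infty)$. Let $g$ be a Lipschitz function of $(\Psi_{kl})_{3\le k<l\le m}$ with values in $[0,1]$. Then
\[
\liminf_{M\to\infty}\liminf_{N\to\infty}\Big(M^s\,\E[\one_\Omega\,g\,\mathcal T_M(f)]-c_*I(f)\,\E g\Big)\ge0 .
\]
\end{enumerate}
\end{prop}

\subsection{Real energies}

For $i\le j$ and $E'>0$, let $\mathcal X_{ij}(E')$ be the set of $x$ such that replacing $H_{ij}$ and $H_{ji}$ by $x$ makes $E'$ an eigenvalue. Let $\bu_x$ be a corresponding unit eigenvector. The next two propositions are proved in Section \ref{s:real}.

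\begin{prop}\label{p:kr}
Let $I\subset[E/2,2E]$ be an interval.
\begin{enumerate}
\item For every bounded, even, measurable function $F$,
\begin{equation}\label{e:kr}
\E\sum_{\lambda_k\in I}F(\bu_k)=\int_I\sum_{i\le j}\E\Big[\sum_{x\in\mathcal X_{ij}(E')}\sgn\big(u_x(i)u_x(j)\big)\,x\,\fp_N(x)F(\bu_x)\Big]\frac{dE'}{E'} .
\end{equation}
\item Let $i<j$, $\bG=(\bH-E')^{-1}$, and $\sigma=\sgn G_{ii}$. Almost surely $\mathcal X_{ij}(E')$ is empty if $G_{ii}G_{jj}<0$. Otherwise it consists of two points $x_\pm$, and
\[
\frac1{x_\pm-H_{ij}}=-G_{ij}\pm\sqrt{G_{ii}G_{jj}},\qquad \bu_{x_\pm}\propto\frac{\bG\be_i}{|G_{ii}|^{1/2}}\mp\sigma\frac{\bG\be_j}{|G_{jj}|^{1/2}},\qquad \sgn\big(u_{x_\pm}(i)u_{x_\pm}(j)\big)=\mp\sigma .
\]
\item For some $\gamma>1$, the variables $\sum_{x\in\mathcal X_{ij}(E')}N|x|\fp_N(x)$ are bounded in $L^\gamma$, uniformly in $i\le j$, $N$, and $E'\in[E/2,2E]$. In particular, $\E\,\#\{k:\lambda_k\in I\}\lesssim N|I|$.
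\end{enumerate}
\end{prop}

\begin{prop}\label{p:real}
Let $\eps>0$ be small, depending only on $\alpha$ and $s$, and let $z=E_N+\iu N^{-1+\eps}$. Then $\mathbf v=(\bG(E_N)-\bG(z))\be_1$ satisfies $\fm(\mathbf v)+\|\mathbf v\|_t\to0$ in probability, for all $p\in(\alpha,s)$ and $t\in(s,1)$.
\end{prop}

\subsection{Scaling limit}

The last proposition is proved in Section \ref{s:limit}.

\begin{prop}\label{p:limit}
The conclusion of Theorem \ref{t:res} holds for $\bG=\bG(z)$, with $z$ as in Proposition \ref{p:real}.
\end{prop}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{t:res}]
By exchangeability, $\fm(\mathbf v)\to0$ implies $N^{1/s}v_2\to0$ in probability. Also $\|\mathbf v\|_2\le\|\mathbf v\|_t$. So the theorem follows from Propositions \ref{p:real} and \ref{p:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vec} and Corollary \ref{c:mf}]
We first record two facts about $\bG=\bG(E_N)$. By Propositions \ref{p:fm}, \ref{p:law}, \ref{p:tail}(1), and \ref{p:real}, the variables $\fm(\bG\be_1)$ and $\|\bG\be_1\|_t$ are tight. Moreover $\langle\bG\be_1,\bG\be_2\rangle\to0$ in probability. Indeed, at $z$ this inner product equals $\Im G_{12}(z)/\Im z$, and $N^{-1/s}/\Im z\to0$.

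Divide \eqref{e:kr} by $N|I_N|$. It suffices to find the limit of the integrand along an arbitrary sequence $E'=E_N\in I_N$. By Proposition \ref{p:kr}(3), the $O(N)$ pairs with $i=j$ or $i\le m$ are negligible. The other $(1+o(1))N^2/2$ pairs contribute equally. We relabel one of them as $(1,2)$, and let $l$ range over the $m$ observed coordinates.

By Theorem \ref{t:res} and Proposition \ref{p:kr}(2), the roots are present in the limit exactly when $R_1R_2>0$. Then $x_\pm\to\pm(R_1R_2)^{-1/2}$. For both roots,
\[
\sgn\big(u_x(1)u_x(2)\big)\,Nx\,\fp_N(x)\longrightarrow-\tfrac\alpha2\sgn(R_1)(R_1R_2)^{\alpha/2}.
\]
Jointly with this, and up to a global sign,
\[
N^{1/s}u_x(l)\longrightarrow(\fc W_l)^{1/s}\,\frac{W_1^{1/s}|R_1|^{-1/2}Z_{1l}\mp\sigma W_2^{1/s}|R_2|^{-1/2}Z_{2l}}{(D_1/|R_1|+D_2/|R_2|)^{1/2}} .
\]
By stability, the right side may be written as $(\fc\,\cV_{12}W_l)^{1/s}Z_l$. Proposition \ref{p:kr}(3) gives uniform integrability. Taking $F=1$ yields the limit of the density, and general $F$ yields the asserted limit law, with the signed measure \eqref{e:V}.

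Now let $q<s$ and choose $p>q$. By exchangeability, the average over all $l$ of a bounded function of $N^{1/s}u_x(l)$ is approximated by its average over $m$ coordinates, for large $m$. Since $\fm(\bu_x)$ is tight, the same holds for the function $|\cdot|^q$. Hence $N^{q/s-1}\|\bu_x\|_q^q$ converges, jointly with the variables above, to $(\fc\,\cV_{12})^{q/s}\E W^{q/s}\E|Z_1|^q$. Inserting functions of this statistic into \eqref{e:kr} proves the first part of the corollary. It also shows that the measure \eqref{e:V} is nonnegative, since the left side of \eqref{e:kr} is nonnegative for $F\ge0$.

In the same way, tightness of $\|\bu_x\|_t$ gives tightness of $\|\bu\|_t$ for every $t\in(s,1)$, and hence of $\|\bu\|_q$ for $q>s$. The lower bound follows from $1=\|\bu\|_2^2\le\|\bu\|_\infty^{2-t}\|\bu\|_t^t$. The exponent $s$ itself is covered by H\"older's inequality.
\end{proof}

\section{Preliminary results}\label{s:prelim}

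\subsection{Resolvent identities and estimates}

Let $\bh$ be the $i$-th row of $\bM$ without its diagonal entry. Then
\begin{equation}\label{e:schur}
G_{ii}=\frac{-1}{z-M_{ii}+\bh^{\mathsf T}\bG^{(i)}\bh},\qquad \bG\be_i=G_{ii}\big(\be_i-\bG^{(i)}\bh\big),\qquad G_{kl}=G^{(i)}_{kl}+\frac{G_{ki}G_{il}}{G_{ii}} .
\end{equation}
The Ward identity $\sum_l|G_{kl}|^2=\Im G_{kk}/\eta$ and Jensen's inequality give
\begin{equation}\label{e:ward}
\frac1N\sum_l|G_{kl}|^{2\beta}\le\Big(\frac{\Im G_{kk}}{N\eta}\Big)^\beta .
\end{equation}
The Ward identity and \eqref{e:schur} also give $\sum_k|G_{kk}-G^{(i)}_{kk}|\le2/\eta$. Hence, for $|T|\le N\eta$,
\begin{equation}\label{e:stab}
\big|\Delta(\bM,z)-\Delta(\bM^{(T)},z)\big|\lesssim\Big(\frac{|T|}{N\eta}\Big)^{\alpha/2}.
\end{equation}

A matrix entry $h$ satisfies $N\P(|h|>T)\lesssim T^{-\alpha}$, and $N\E[|h|^\gamma\one\{|h|\le T\}]\lesssim T^{\gamma-\alpha}$ for $\gamma>\alpha$. Optimizing over $T$ gives, for at most $N$ independent entries $h_l$ and constants $c_l\ge0$,
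\begin{equation}\label{e:sum}
\P\Big(\sum_l|h_l|^\gamma c_l>y\Big)\lesssim\Big(\frac1{Ny}\sum_lc_l\Big)^{\alpha/\gamma}.
\end{equation}

\subsection{Adding a row}

In the rest of this section $\bM$ is deterministic, of dimension at most $N$, and $\kappa=\Delta(\bM,z)$ is at most a small constant $\kappa_0$. In particular $\eta\ge1/N$. Let $h_0$ and $\bh=(h_l)$ be independent matrix entries.

\begin{lem}\label{l:row}
The variable $Y=z-h_0+\bh^{\mathsf T}\bG\bh$ has the following properties.
\begin{enumerate}
\item If $f$ is bounded by $1$ and $1$-Lipschitz, then $|\E f(Y)-\E f(X)|\lesssim\kappa^c$.
\item For each $\theta<1$ and all $\delta>0$, we have $\P(|Y|\le\delta)\lesssim\delta^\theta$.
\end{enumerate}
Both remain true if one coordinate of $\bh$ is set to zero. They also hold uniformly if $(a_+,a_-)$ is replaced by a nearby pair in both \eqref{e:X} and \eqref{e:Delta}.
\end{lem}

\begin{proof}
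(1) Outside an event of probability $O(T^{-\alpha})$, all $|h_l|$ are at most $T\ge1$. On the remaining event, subadditivity and \eqref{e:ward} bound the expectations of
\[
\Big|\sum_{k\ne l}h_kh_lG_{kl}\Big|^{2\beta}\qquad\text{and}\qquad\Big(\sum_kh_k^2\Im G_{kk}\Big)^\beta
\]
by $CT^2\kappa$. We take $T$ to be a small negative power of $\kappa$. It remains to compare $\sum_kh_k^2\Re G_{kk}$ with $X-E$. The assumption on $\fp$ gives, for real $x$,
\[
N\E\big[1-e^{\iu xh^2}\big]=\Gamma(1-\tfrac\alpha2)(-\iu x)^{\alpha/2}+O\big(N^{-c}(|x|^{\alpha/2}+|x|^\beta)\big).
\]
Since $|G_{kk}|\le N$, the characteristic functions of the two variables at $y$ therefore differ by $O(\kappa^c(|y|^{\alpha/2}+|y|))$. The variable $X$ has a bounded density and polynomially decaying tails, so Esseen's smoothing inequality gives the claim.

(2) We may assume $\delta\ge1/N$, since $\Im Y\ge\eta$. By H\"older's inequality and \eqref{e:Delta}, there are constants $c_0,C_0>0$ and a set $\mathcal K$ of at least $c_0N$ indices on which $c_0\le|\Re G_{kk}|\le C_0$. Call a pair $k\ne l$ in $\mathcal K$ \emph{regular} if $|G_{kl}|\le c_0/2$. By \eqref{e:ward}, all but $O(\kappa N^2)$ pairs are regular.

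For $n\ge0$ with $2^{n\alpha}\le cN$, let $\mathcal C_n=\{k\in\mathcal K:2^{-n}\le|h_k|<2^{1-n}\}$. Each $k\in\mathcal K$ lies in $\mathcal C_n$ with probability comparable to $2^{n\alpha}/N$. Split $\mathcal K$ into $\lceil3/\alpha\rceil$ parts of nearly equal size. Within each part, the number of regular pairs in $\mathcal C_n$ has mean of order $2^{2n\alpha}$ and variance $O(2^{3n\alpha})$. So it vanishes with probability $O(2^{-n\alpha})$. By independence of the parts, the first $n_*$ for which $\mathcal C_{n_*}$ contains a regular pair satisfies $\P(n_*>n)\lesssim2^{-3n}$.

Condition on the sets $\mathcal C_n$, and on all entries except one regular pair in $\mathcal C_{n_*}$. After multiplication by $2^{n_*}$, these two entries have bounded densities and bounded supports. The variable $4^{n_*}\Re Y$ is a quadratic polynomial in them, whose Hessian and inverse Hessian are bounded. After diagonalizing, its law is dominated by a translate of the convolution of two densities that are bounded in $L^r$ for every $r<2$. By Young's inequality, the conditional probability that $|Y|\le\delta$ is $O((4^{n_*}\delta)^\theta)$. We sum over $n_*$, noting that $n_*$ fails to exist with probability $O(N^{-3})$.

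The same arguments prove the two variants.
\end{proof}

By truncation, the lemma also compares $\E f(Y)$ with $\E f(X)$, up to $O(\kappa^c)$, for the test functions used below that have a singularity $|y|^{-\gamma}$ with $\gamma<1$.

\subsection{The transfer kernel}

Now single out an index $k$ of $\bM$, and set
\[
r=G_{kk},\qquad \su=h_k|r|^{1/2},\qquad \sq=z-h_0+\bh^{\mathsf T}\bG\bh,\qquad \nu=N|r|^{-\alpha/2}\,\P .
\]
Under $\nu$, the density of $\su$ is at most $C|\su|^{-1-\alpha}$. For $\zeta\in\overline{\mathbb H}$ with $|\zeta|=1$, let $\nu_\zeta$ be the measure under which $\su$ has density $\frac\alpha2|\su|^{-1-\alpha}$ and $\sq=X+\zeta\su^2$, with $X$ independent of $\su$. For $t\in(\alpha,1)$, including $t=s$, set
\[
\Lambda_t=|\su|^t|\sq|^{-(t+\alpha)/2}.
\]

\begin{lem}\label{l:ker}
The following statements hold.
\begin{enumerate}
\item If $\alpha<t_1<1$ and $(t_1-\alpha)/2<t_2<1$, then the integral of $|\su|^{t_1}|\sq|^{-t_2}$ is $O(1)$ under both $\nu$ and $\nu_\zeta$. Its $\nu$-integral over an event $\mathcal A$ that does not involve $h_k$ is $O(\P(\mathcal A)^c)$.
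\item If $f$ is a bounded H\"older function of $(\log|\su|,\log\sq)$, then
\[
\Big|\int f\Lambda_t\,d\nu-\int f\Lambda_t\,d\nu_\zeta\Big|\lesssim\big(\kappa+\big|\zeta-r/|r|\big|\big)^c .
\]
\item We have $\int V_t(-1/\sq)\Lambda_t\,d\nu_\zeta\le\lambda(t)V_t(\zeta)$, with equality for $\zeta=\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\sq=Y+2b\su+\su^2r/|r|$. Here $Y$ is the value of $\sq$ at $h_k=0$, and $b=|r|^{-1/2}\sum_{l\ne k}G_{kl}h_l$. Let $\widetilde Y=z-h_0+\bh^{\mathsf T}\bG^{(k)}\bh$. By \eqref{e:schur}, the roots $u_1,u_2$ of this quadratic polynomial in $\su$ satisfy
\[
|u_1u_2|=|Y|,\qquad |u_1-u_2|^2=4|\widetilde Y| .
\]
By \eqref{e:stab}, Lemma \ref{l:row} applies to both $Y$ and $\widetilde Y$ once $\kappa_0$ is small enough.

(1) Let $\gamma=t_2-(t_1-\alpha)/2\in(0,1)$, and consider
\[
J=\int_{\mathbb R}|\su|^{-(1+\alpha-t_1)}|\su-u_1|^{-t_2}|\su-u_2|^{-t_2}d\su .
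\]
The three exponents lie in $(0,1)$ and sum to $1+2\gamma$. Let $d$ and $\delta$ be the longest and shortest sides of the triangle with vertices $0,u_1,u_2$. Splitting $\mathbb R$ according to the nearest vertex gives $J\lesssim d^{-2\gamma}(d/\delta)^e$. Here $e$ is any positive number such that $1+e$ exceeds the sum of the exponents at the ends of the shortest side. We may take $e=\gamma$ if that side contains $0$, and $e=2\gamma$ otherwise. Hence
\[
J\lesssim|Y|^{-\gamma}+|\widetilde Y|^{-\gamma}.
\]
The claims for $\nu$ follow from Lemma \ref{l:row}(2) and H\"older's inequality. For $\nu_\zeta$ the same bound holds with $Y=\widetilde Y=X$.

(2) Let $\delta=\kappa+|\zeta-r/|r||$, which we may assume is small, and let $T$ be a small negative power of $\delta$. Apply (1) with slightly perturbed exponents. It shows that inserting smooth cutoffs to $|\su|,|\sq|\in[1/T,T]$ changes both integrals by $O(T^{-c})$. The integrand then has H\"older norm at most $CT^C$. On its support, the $\nu$-density of $\su$ is $\frac\alpha2|\su|^{-1-\alpha}(1+O(N^{-c}))$, because $|r|\le N$. The pair $(Y,b)$ is independent of $\su$. By \eqref{e:ward} and \eqref{e:sum}, we have $|b|\le\kappa^c$ with probability $1-O(\kappa^c)$. So Lemma \ref{l:row}(1) bounds the remaining difference by $CT^C\delta^c$.

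(3) For $\zeta=\pm1$, substitute $y=\su^2$ and use \eqref{e:K}. For $w\in\mathbb H$ and $\zeta=w/|w|$, the integral divided by $V_t(\zeta)$ equals
\[
\frac\alpha2\int_{\mathbb R}|x|^{t-\alpha-1}\,\E\bigg[\frac{|w|^{(t-\alpha)/2}}{|X+x^2w|^{(t+\alpha)/2}}\cdot\frac{V_t\big(-1/(X+x^2w)\big)}{V_t(w)}\bigg]dx .
\]
The integrand is the exponential of a harmonic function of $w$, so this expression is subharmonic. It depends only on $\arg w$, and hence is convex in $\arg w$. It is continuous on $[0,\pi]$ by dominated convergence, since $|X+\zeta\su^2|\ge||X|-\su^2|$. It equals $\lambda(t)$ at both endpoints, which proves the claim.
\end{proof}

\section{Fractional moments}\label{s:fm}

\subsection{Path expansion}\label{s:path}

A \emph{path} is a sequence $\pi=(v_0,\dots,v_L)$ of distinct indices. For $-1\le a\le L$, let $\bM_a$ be $\bM$ with $v_{a+1},\dots,v_L$ deleted, and let $\bG^a$ be its resolvent. We call $\bM_{-1}$ the \emph{base}. Set
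\[
r_a=G^a_{v_av_a},\qquad w_a=r_0\prod_{b=1}^a\big(-M_{v_bv_{b-1}}r_b\big),\qquad \phi_a=|w_a||r_a|^{-1/2}.
\]
Iterating the second identity in \eqref{e:schur} gives
\begin{equation}\label{e:saw}
G_{ij}=\sum_{L<\ell}\ \sum_{\pi:\,v_0=j,\,v_L=i}w_L+\sum_{\pi:\,L=\ell,\,v_L=i}w_\ell\,\frac{G^0_{v_0j}}{r_0}.
\end{equation}
By the Ward identity, the last ratio has modulus at most $(\eta|r_0|)^{-1/2}$.

For $a\ge1$, adding $v_a$ to $\bM_{a-1}$ is the situation of Lemma \ref{l:ker}, with $k=v_{a-1}$, $r=r_{a-1}$, and $\sq=-1/r_a$. We have
\[
\phi_a=\phi_{a-1}|\su||\sq|^{-1/2},\qquad |w_a|=\phi_{a-1}|\su||\sq|^{-1}.
\]
So for any $f\ge0$,
\begin{equation}\label{e:step}
N\,\E\big[\phi_a^t|r_a|^{\alpha/2}f\,\big|\,\bM_{a-1}\big]=\phi_{a-1}^t|r_{a-1}|^{\alpha/2}\int f\Lambda_t\,d\nu .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:fm}]
Apply the subadditivity of $|\cdot|^t$ to \eqref{e:saw}. There are at most $N^L$ paths of length $L$ with $v_L=i$. If $\Delta(\bM,z)\le\kappa_t$, then \eqref{e:stab} gives $\Delta(\bM_a,z)\le2\kappa_t$ for all $a$. We insert these indicators and integrate the rows of $v_L,v_{L-1},\dots,v_0$ in turn.

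For the row of $v_L$, we have $|r_L|^{\theta-t}|w_L|^t=\phi_{L-1}^t|\su|^t|\sq|^{-\theta}$. By Lemma \ref{l:ker}(1), $N$ times its conditional expectation is at most $C\phi_{L-1}^t|r_{L-1}|^{\alpha/2}V_t(r_{L-1})$. For each intermediate row, use \eqref{e:step} with $f=V_t(r_a)$ and Lemma \ref{l:ker}(2),(3). This reproduces the same expression at the previous index, with a factor $\rho=\lambda(t)+C\kappa_t^c$. We choose $\kappa_t$ so that $\rho<1$. For the row of $v_0$, Lemma \ref{l:row}(2) bounds the expectation of $|r_0|^\gamma$ for every $\gamma\in[0,1)$.

Thus paths of length $L<\ell$ contribute $O(\rho^L)$. The last sum in \eqref{e:saw} contributes $O(N\eta^{-t/2}\rho^\ell)$, which is smaller than any power of $N$.
\end{proof}

\subsection{Proof of Proposition \ref{p:law}}

We refer to the averages of $(\Re G_{kk})_\pm^{\alpha/2}$, $(\Im G_{kk})^\beta$, and $|G_{kk}|^\beta$ in \eqref{e:Delta} as the \emph{four averages}. In this proof their argument $\eta$ stands for $z=E_N+\iu\eta$.

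\emph{Step 1: Descent.} The Ward identity gives $(\Im G_{kk})^\beta\le\eta^\beta\sum_l|G_{kl}|^{2\beta}$. Apply Proposition \ref{p:fm} with $t=\theta=2\beta$. On the event $\Delta\le\kappa_{2\beta}$, and outside an event of probability $O(\eta^{\beta/8})$, it gives
\begin{equation}\label{e:im}
\frac1N\sum_k\big(\Im G_{kk}(\eta)\big)^\beta\le\eta^{7\beta/8}.
\end{equation}
For $\eta'\le\eta$ we have $\|\bG(\eta')\be_k\|_2\le(\eta/\eta')\|\bG(\eta)\be_k\|_2$. The resolvent identity then gives
\[
|G_{kk}(\eta')-G_{kk}(\eta)|\le(\eta/\eta')\Im G_{kk}(\eta).
\]
So \eqref{e:im} implies that the four averages vary by $O(\eta^c)$ on $[\eta^{3/2},\eta]$.

We iterate this along the scales $\eta_*^{(3/2)^n}$, for small $\eta_*$. The errors and the exceptional probabilities are summable. Hence, on the event that $\Delta\le\kappa_{2\beta}/2$ at $\eta_*$, and outside an event of probability $O(\eta_*^c)$, the four averages vary by $O(\eta_*^c)$ on $[N^{-1+\eps},\eta_*]$.

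\emph{Step 2: Concentration.} We argue as in \cite{BG13}. Let $\eta\ge N^{-1/8}$. Each of the four functions being averaged is within $O(N^{-\alpha/16})$ of a function with Lipschitz constant $O(N^{1/8})$. Resampling one row changes the average of the latter by $O(N^{1/8}/(N\eta))$. By the Efron--Stein inequality, its variance is $O(N^{-1/2})$. So the four averages are within $O(N^{-\alpha/16})$ of their means, with probability $1-O(N^{-1/4})$.

\emph{Step 3: Convergence.} At a fixed $\eta_*$, Step 2 and \cite{BCC} show that the four averages converge to the corresponding moments of $R_\star(E+\iu\eta_*)$. The real part of the sum in \eqref{e:rde} is $\frac\alpha2$-stable. Its scale is bounded below as $\eta_*\downarrow0$, by Lemma \ref{l:abl} and Fatou's lemma. Hence $\P(|R_\star|>y)\lesssim1/y$, and Lemma \ref{l:abl} shows that these moments tend to $a_+$, $a_-$, $0$, and $\E|R|^\beta$.

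Since $\eta_*$ is arbitrarily small, Step 1 shows that at $\eta=N^{-1/8}$ the four averages converge in probability to these four numbers. By \eqref{e:im} and Step 2, the mean of the third is $O(N^{-c})$.

\emph{Step 4: The rate.} Let $\bar a_\pm$ be the means of the first two averages at $\eta=N^{-1/8}$. With probability $1-O(N^{-1/4})$, the minor $\bH^{(1)}$ satisfies $\Delta\le N^{-c}$ relative to the pair $\bar a_\pm$. Since $|G_{11}|\le N^{1/8}$, Lemma \ref{l:row} gives
\[
\bar a_\pm=\E(-1/\bar X)_\pm^{\alpha/2}+O(N^{-c}),
\]
where $\bar X$ is defined by \eqref{e:X} with $\bar a_\pm$ in place of $a_\pm$. In terms of $\bar y=e^{-\iu\pi\alpha/4}\bar a_++e^{\iu\pi\alpha/4}\bar a_-$, this reads $\bar y=\varphi(\bar y)+O(N^{-c})$, where
\[
\varphi(y)=\frac1{\Gamma(\alpha/2)}\int_0^\infty x^{\alpha/2-1}\exp\big(\iu xE-\Gamma(1-\tfrac\alpha2)x^{\alpha/2}y\big)dx .
\]
The function $y-\varphi(y)$ is holomorphic and nonconstant on $\{\Re y>0\}$. It vanishes at the limit of $\bar y$, and this zero has finite order. Hence $|\bar a_\pm-a_\pm|\le N^{-c}$. Applying Step 1 with $\eta_*=N^{-1/8}$ completes the proof. \qed

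\subsection{Deleting indices}

\begin{lem}\label{l:del}
Let $z$ be admissible. Uniformly over deterministic sets $T$ with $|T|\le\ell'$ and $1,2\notin T$,
\[
N^{1/s}|G_{12}-G^{(T)}_{12}|+\|(\bG-\bG^{(T)})\be_1\|_2\to0\qquad\text{in probability.}
\]
\end{lem}

\begin{proof}
Delete the indices $i\in T$ one at a time, and let $\bG'$ be the current resolvent. Fix a small $\delta>0$. By Proposition \ref{p:fm}, exchangeability, and Lemma \ref{l:row}(1), the bounds
\[
|G'_{1i}|+|G'_{2i}|\le N^{-1/t+\delta},\qquad \|\bG'\be_i\|_2+|G'_{ii}|^{-1}\le N^\delta
\]
fail on $\Omega$ with probability $O(N^{-c})$. Take a union bound over $i$ and apply the last identity in \eqref{e:schur}, with $t$ chosen so that $2/t>1/s$.
\end{proof}

\section{Tail asymptotics}\label{s:tail}

Throughout this section $z$ is admissible and $x=MN^{-1/s}$, so that $N^{-1}x^{-s}=M^{-s}$.

\subsection{The size-biased path}

Fix a good base, and add vertices $v_0,v_1,\dots,v_\ell$ to it one at a time. All the resulting matrices are good, whatever the new entries are. We use the notation of Section \ref{s:path}. Set $S_a=\log\phi_a$, and let $\cF_a$ be generated by the base and the rows up to $v_a$.

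We weight the law of the row of $v_0$ by $\phi_0^s\omega(r_0)$. By Lemma \ref{l:row}, its total mass is $m_0+O(N^{-c})$, where $m_0=\E[|R|^{s/2}\omega(R)]$. For $a\ge1$ we give the row of $v_a$ the kernel
\[
\frac{V_s(r_a)}{V_s(r_{a-1})}\,\Lambda_s\,d\nu .
\]
Since $\lambda(s)=1$, Lemma \ref{l:ker} shows that its mass is at most $1+O(N^{-c})$. Divide each of these measures by a deterministic upper bound of the stated form, and kill the process with the remaining probability. Call the resulting law $\Q$. Functionals are set to zero after killing. By \eqref{e:step}, for $L\le\ell$ and $\cF_L$-measurable $F\ge0$,
\begin{equation}\label{e:many}
N^L\,\E\big[\phi_L^s\,\omega(r_L)F\big]=(m_0+o(1))\,\E_\Q F .
\end{equation}

\begin{lem}\label{l:spine}
The following statements hold uniformly in the base.
\begin{enumerate}
\item For each small $\gamma>0$ there is $\rho<1$ such that $\E_\Q[e^{\gamma(S_b-S_a)}\mid\cF_a]\lesssim\rho^{b-a}$ for $a\le b$. Also $\E_\Q e^{\gamma S_0}\lesssim1$. The number of visits of $(S_a)$ to any unit interval has bounded second moment.
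\item Let $F$ be Lipschitz with $|F(y)|\lesssim e^{-c|y|}$. For fixed $M$,
\[
\sum_{L\le\ell}\E_\Q F(S_L-\log x)\longrightarrow\frac1{|\lambda'(s)|}\int_{\mathbb R}F(y)\,dy .
\]
This remains true if a different base is used for each $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $t=s+\gamma$. By Lemma \ref{l:ker}, the conditional expectation of $e^{\gamma S_a}V_t(r_a)/V_s(r_a)$ given $\cF_{a-1}$ is at most $\lambda(t)+o(1)$ times its value at $a-1$. This gives the first bound, and Lemma \ref{l:row}(2) gives the second. So after any visit to a unit interval, the conditional expected number of further visits is $O(1)$. This gives the last claim.

(2) We first show that the $r_a$ are nearly real. Let $\vartheta(r)=\Im r/|r|$ and $t=s+2\gamma$. Under $\nu_\zeta$ we have $\vartheta(-1/\sq)=\vartheta(\zeta)\su^2/|\sq|$. So by Lemma \ref{l:ker}(2),(3), the numbers
\[
\vartheta_a=\E_\Q\big[\vartheta(r_a)^\gamma V_t(r_a)/V_s(r_a)\big]
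\]
satisfy $\vartheta_a\le\lambda(t)\vartheta_{a-1}+O(N^{-c})$. Lemma \ref{l:row} gives $\vartheta_0\lesssim N^{-c}$. Hence $\vartheta_a\lesssim N^{-c}$ for all $a$.

Next define a Markov random walk $(\sigma_a,\widehat S_a)$ on $\{\pm\}\times\mathbb R$. Its initial law is that of $(\sgn R,\frac12\log|R|)$, weighted by $|R|^{s/2}\omega(R)/m_0$. From the state $\sigma$, we draw $(\su,\sq)$ from the probability measure $V_s(-1/\sq)V_s(\sigma)^{-1}\Lambda_s\,d\nu_\sigma$. The new state is $-\sgn\sq$, and the increment is $\log(|\su||\sq|^{-1/2})$. The increments have densities and exponential moments, and their stationary mean is $\lambda'(s)<0$.

For fixed $L$, let $F_a(\sigma,y)=\E[F(\widehat S_L-\log x)\mid\sigma_a=\sigma,\widehat S_a=y]$. Extend it to $F_a(r,y)$ by linear interpolation in $\arg r$. These functions are uniformly bounded and Lipschitz in $(\arg r,y)$. Apply Lemma \ref{l:ker}(2), with $\zeta=\pm1$ nearest to $r_{a-1}/|r_{a-1}|$. It gives
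\[
\big|\E_\Q F_a(r_a,S_a)-\E_\Q F_{a-1}(r_{a-1},S_{a-1})\big|\lesssim N^{-c}.
\]
Lemma \ref{l:row} treats $a=0$. Hence $\E_\Q F(S_L-\log x)=\E F(\widehat S_L-\log x)+O(\ell N^{-c})$.

Since $x\to0$, the Markov renewal theorem \cite{Kes} shows that the sum of $\E F(\widehat S_L-\log x)$ over all $L\ge0$ has the stated limit. As in (1), the terms with $L>\ell$ sum to $O(x^{-\gamma}\rho^\ell)=o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:tail}(1)}

Set $c_*=m_0/|\lambda'(s)|$ and $F(y)=e^{-sy}\Theta(e^y)$, so that $\int F=I(\Theta)$. Apply the subadditivity of $\Theta$ to \eqref{e:saw} with $(i,j)=(1,2)$. Since $\Theta(y)\le|y|^t$, the last sum there is negligible, by the proof of Proposition \ref{p:fm}. There are at most $N^{L-1}$ paths of length $L$ from $2$ to $1$, and on $\Omega$ their bases are good. By \eqref{e:many} and Lemma \ref{l:spine}(2),
\[
\E[\one_\Omega\mathcal T_M(\Theta)]\le\sum_{1\le L<\ell}N^{L-1}\E\big[\one_{\{\text{base good}\}}\,\omega(r_L)\Theta(\phi_L/x)\big]+o(1)\le c_*M^{-s}I(\Theta)+o(1).
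\]

For the unweighted bound, take $M=1$ and use
\[
\Theta(w_L/x)\le\max\big\{|\su/\sq|^p,|\su/\sq|^t\big\}\,\Theta(\phi_{L-1}/x).
\]
By Lemma \ref{l:ker}(1), $N$ times the expectation of this over the last row is at most $C\omega(r_{L-1})\Theta(\phi_{L-1}/x)$. We are left with the same sum as before, with the index shifted by one. The argument applies equally to minors. \qed

\subsection{Proof of Proposition \ref{p:tail}(2)}

For a path and $a\ge1$, write $h_l=M_{v_al}$ and define
\[
\fd_a=\frac{\sum_{l\ne v_{a-1}}|h_lG^{a-1}_{lv_0}|}{|h_{v_{a-1}}G^{a-1}_{v_{a-1}v_0}|},\qquad \mathcal D_L=\Big\{\sum_{a=1}^L\fd_a\le\frac12\Big\}.
\]
By \eqref{e:schur}, on $\mathcal D_L$ we have
\begin{equation}\label{e:dom}
\frac{|G^L_{v_Lv_0}|}{|w_L|}=1+O\Big(\sum_{a\le L}\fd_a\Big),\qquad \frac12\le\frac{|G^L_{v_Lv_0}|}{|w_L|}\le2 .
\end{equation}
For distinct paths from $2$ to $1$, these events are disjoint. To see this, follow both paths from the vertex $1$. Where they first separate, two different terms of the same sum would each have to be the largest.

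\begin{lem}\label{l:single}
Fix $A>0$. Let the base be a minor of $\bH$ conditioned to be good, and let $g_a$ be the function $g$ evaluated on $\bG^a$ at fixed indices of the base. There are numbers $\delta_M$, tending to $0$ as $M\to\infty$, such that the following holds with $\Q$-probability at least $1-\delta_M-o(1)$. For every $L\le\ell$ before killing with $|S_L-\log x|\le A$, we have $\sum_{a\le L}\fd_a\le\delta_M$ and $|g_L-g_{-1}|=o(1)$.
\end{lem}

\begin{proof}
Set
\[
\overline\fm_a=\frac1N\sum_l\fm(\bG^a\be_l),\qquad U_a=|r_a|^{-p/2}\,\fm(\bG^a\be_{v_a}).
\]
By Proposition \ref{p:tail}(1) and the bound $|y|^p\le1+\Theta(y)$, we have $\overline\fm_{-1}\le K-1$ with probability $1-O(1/K)$. We work on this event. Let $\tau_1$ be the first $a$ with $\overline\fm_a>K$.

By \eqref{e:schur}, we have $U_a\le e^{p(S_a-S_{a-1})}U_{a-1}+\upsilon_a$, where
\[
\upsilon_a=|r_a|^{p/2}\Big(1+\sum_{l\ne v_{a-1}}|h_l|^p\,\fm(\bG^{a-1}\be_l)\Big).
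\]
For $a=0$ the first term is absent and the sum is over all $l$. On $\{a\le\tau_1\}$, the bound \eqref{e:sum} and Lemma \ref{l:ker}(1) give $\E_\Q[\upsilon_a^c\mid\cF_{a-1}]\le C_K$. For $a=0$ we use Lemma \ref{l:row}(2) instead. Lemma \ref{l:spine}(1) then yields
\begin{equation}\label{e:U}
\E_\Q\big[U_a^c\one\{a\le\tau_1\}\big]\le C_K .
\end{equation}

By the last identity in \eqref{e:schur},
\[
\frac1N\sum_l\fm\big((\bG^a-\bG^{a-1})\be_l\big)=N^{-p/s}U_a^2 .
\]
By \eqref{e:U}, the sum of these quantities over $a\le\min\{\tau_1,\ell\}$ is $o(1)$ with high probability. Hence $\tau_1>\ell$ with high probability. The left side is the average over pairs $(k,l)$ of the $p$-th power of the change in $N^{1/s}G_{kl}$. Since $\Q$ is invariant under relabeling the base, this also proves the claim about $g$.

Next, \eqref{e:U}, Lemma \ref{l:spine}(1), and the Cauchy--Schwarz inequality show that $\sum_a\phi_a^pU_a\le K'$ with probability close to $1$, if $K'$ is large in terms of $K$. On $\mathcal D_a$, \eqref{e:schur} and \eqref{e:dom} give
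\[
\fm(\bG^a\be_{v_0})\le2\sum_{b\le a}\phi_b^pU_b .
\]
Let $\tau_2$ be the first $a$ at which one of the following occurs: $\phi_a<M^{1/2}N^{-1/s}$, the event $\mathcal D_a$ fails, or $\sum_{b\le a}\phi_b^pU_b>K'$. For $1\le a\le\tau_2$, \eqref{e:dom} gives
\[
\fd_a\le\frac{2}{|\su|\phi_{a-1}}\sum_{l\ne v_{a-1}}|h_l||G^{a-1}_{lv_0}| .
\]
We bound the tail of the sum using \eqref{e:sum} and $\fm(\bG^{a-1}\be_{v_0})\le2K'$. Lemma \ref{l:ker}(1) transfers this bound to $\Q$ and controls a small negative moment of $|\su|$. We obtain
\[
\E_\Q\big[\min\{1,\fd_a\}\mid\cF_{a-1}\big]\le C_{K'}(N^{1/s}\phi_{a-1})^{-c}.
\]
The walk has a bounded expected number of visits to each unit interval. So the sum of these bounds over $a\le\tau_2$ has expectation at most $C_{K'}M^{-c/2}$.

Thus, with probability close to $1$ for large $M$, we have $\sum_{a\le\tau_2}\fd_a\le M^{-c/4}$, and only the first alternative can trigger $\tau_2$. By Lemma \ref{l:spine}(1), the walk then returns above $\log x-A$ with probability $O(M^{-\gamma/2})$. We conclude by choosing $K$ large, then $K'$, and then $M$.
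\end{proof}

Let $J_n$ denote $\E[\one_\Omega\,g\,\mathcal T_M(f)]$, computed for the top left $n\times n$ minor. Lemma \ref{l:row}(2) shows that the integrand is uniformly integrable. So Lemma \ref{l:del} gives $J_n=J_N+o(1)$, uniformly for $N-\ell'\le n\le N$.

There are $(1+o(1))N^{L-1}$ paths of length $L\le\ell$ from $2$ to $1$ that avoid $3,\dots,m$. Since the events $\mathcal D_L$ are disjoint,
\[
J_n\ge(1-o(1))\sum_{L=1}^\ell N^{L-1}\,\E\big[\one_{\{\text{base good}\}}\one_{\mathcal D_L}\,g\,\mathcal T_M(f)\big].
\]
Here the base has dimension $n-L-1$, and its constant $c$ is chosen so that its goodness implies $\Omega$. Average over $n$, and keep the terms whose base has dimension between $N-\ell'$ and $N-\ell-1$. Each such dimension occurs with all $L\in[1,\ell]$, and $\ell/\ell'\to0$. By \eqref{e:many}, $M^sJ_N+o(1)$ is therefore at least an average, over these dimensions, of
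\[
m_0\,\E_\Q\sum_{L=1}^\ell\one_{\mathcal D_L}\,g_L\,e^{-s(S_L-\log x)}f\Big(\frac{|G^L_{v_Lv_0}|}{x|r_L|^{1/2}}\Big).
\]

Let $F(y)=e^{-sy}f(e^y)$. By \eqref{e:dom}, only times with $|S_L-\log x|\le A$ contribute, for some $A$ depending on $f$. Their number has bounded second moment. So Lemma \ref{l:single} and \eqref{e:dom} allow us to replace the summand by $g_{-1}F(S_L-\log x)$, with an error that vanishes as $N\to\infty$ and then $M\to\infty$. The missing term $L=0$ tends to zero. Applying Lemma \ref{l:spine}(2) conditionally on the base gives $c_*I(f)\E g_{-1}+o(1)$. Finally, $\E g_{-1}=\E g+o(1)$ by Lemma \ref{l:del}. \qed

\section{Real energies}\label{s:real}

\subsection{Proof of Proposition \ref{p:kr}}

(1) The spectrum is almost surely simple, and
\[
\lambda_k=\sum_{i\le j}H_{ij}\partial_{ij}\lambda_k,\qquad \partial_{ij}\lambda_k=(2-\delta_{ij})u_k(i)u_k(j).
\]
Multiply the first identity by $\lambda_k^{-1}F(\bu_k)\one\{\lambda_k\in I\}$. In the term $(i,j)$, integrate over $H_{ij}$ using the area formula for the Lipschitz map $H_{ij}\mapsto\lambda_k$. This gives \eqref{e:kr}. Each term is integrable, since $|x|\fp_N(x)$ is bounded and, by (2) and its diagonal analogue below, $\mathcal X_{ij}$ has at most two points.

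(2) Put $\delta=x-H_{ij}$. The eigenvalue equation is
\[
\bu=-\delta\big(u(j)\bG\be_i+u(i)\bG\be_j\big).
\]
Its components $i$ and $j$ have a nonzero solution if and only if $(\delta^{-1}+G_{ij})^2=G_{ii}G_{jj}$. In that case $u(i)(\delta^{-1}+G_{ij})=-G_{ii}u(j)$, which gives the stated formulas. For $i=j$ there is a single root, with $\delta^{-1}=-G_{ii}$.

(3) Let $\mathsf w_{ij}=\sum_{x\in\mathcal X_{ij}}N|x|\fp_N(x)$. This variable does not depend on $H_{ij}$. So we may condition on the event $|H_{ij}|\le CN^{-1/\alpha}$, which has probability at least $1/2$. On this event,
\[
N|x|\fp_N(x)\lesssim(N^{-1/\alpha}+|x|)^{-\alpha}\lesssim|\delta|^{-\alpha}.
\]
For $i\ne j$ we have $|G_{ij}|^2=|G_{ii}||G_{jj}-G^{(i)}_{jj}|$. Hence, for $\gamma\ge1$ and $i\le j$,
\begin{equation}\label{e:w}
\E\,\mathsf w_{ij}^\gamma\lesssim\E|G_{ii}|^{\alpha\gamma}+\E|G_{jj}|^{\alpha\gamma}+\E|G^{(i)}_{jj}|^{\alpha\gamma}.
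\end{equation}
The same bound holds for every principal submatrix of $\bH$, and after adding a deterministic diagonal matrix.

Fix $\theta\in(\alpha,1)$. Let $\mathcal M(v)$ be the supremum of $\E|(\bM+\mathbf V-E')^{-1}_{ii}|^\theta$ over all principal submatrices $\bM$ of $\bH$, all indices $i$, and all deterministic diagonal $\mathbf V$ with $\|\mathbf V\|\le v$. Integrating over $H_{ii}$ gives $\mathcal M(v)\lesssim N^{1/\alpha}$. By \eqref{e:w}, it suffices to prove $\mathcal M(0)\lesssim1$.

Let $Y=-1/G_{ii}$ for the matrix $\bM+\mathbf V$. By \eqref{e:schur} and homogeneity,
\[
Y-E'+V_{ii}=H_{ii}\partial_{ii}Y+\frac12\sum_{k\ne i}H_{ik}\partial_{ik}Y .
\]
Moreover, $Y=y$ exactly when $E'$ is an eigenvalue of $\bM+\mathbf V+y\be_i\be_i^{\mathsf T}$. So the area formula shows that the density $f$ of $Y$ satisfies
\[
|y-E'+V_{ii}|\,f(y)\le\frac1N\sum_k\E\,\mathsf w_{ik}
\]
for almost every $y$, with $\mathsf w_{ik}$ computed for this last matrix. If $v+\delta\le E'/2$, then \eqref{e:w} gives $f\lesssim\mathcal M(v+\delta)^{\alpha/\theta}$ on $[-\delta,\delta]$. Therefore
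\[
\mathcal M(v)\lesssim\delta^{-1}+\mathcal M(v+\delta)^\alpha .
\]
Take $v_n=(1-2^{-n})E'/2$. The finite number $\mathcal M_*=\sup_n2^{-n}\mathcal M(v_n)$ then satisfies $\mathcal M_*\lesssim1+\mathcal M_*^\alpha$. Since $\alpha<1$, we get $\mathcal M(0)\le\mathcal M_*\lesssim1$. The bound on the number of eigenvalues follows from \eqref{e:kr}. \qed

\subsection{Proof of Proposition \ref{p:real}}

The norms $\|\cdot\|_t$ decrease in $t$, so we may take $t$ close to $s$. Let $\eta_k=N^{-1+k\eps}$. Constants $C$ in exponents depend only on $s$. By Proposition \ref{p:kr}(3), with high probability no eigenvalue is within $N^{-1-\eps}$ of $E_N$, and at most $N^{4\eps}$ eigenvalues are within $\eta_3$ of $E_N$. Let $\mathcal U$ be the set of their eigenvectors.

For a large integer $P=P(\eps)$, define
\[
\mathsf r_\eta(y)=\prod_{n=1}^P\frac{\iu n\eta}{E_N+\iu n\eta-y}=\sum_{n=1}^P\frac{O(\eta)}{y-E_N-\iu n\eta}.
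\]
The coefficients in the last sum do not depend on $y$. For real $y$, the modulus $|\mathsf r_\eta(y)|$ is comparable to $1$ if $|y-E_N|\le\eta$. It is at most $N^{-10/s}$ if $|y-E_N|\ge N^\eps\eta$.

\emph{Step 1.} We claim that with high probability
\begin{equation}\label{e:ut}
\|\bu\|_t^t\le N^{C\eps}\qquad\text{for all }\bu\in\mathcal U .
\end{equation}
Let $\Pi$ be the spectral projection of $\bH$ onto $[E_N-\eta_4,E_N+\eta_4]$. Then $\Pi_{ll}\le2\eta_4^2\|\bG(E_N+\iu\eta_4)\be_l\|_2^2$. Apply Proposition \ref{p:fm} with both exponents equal to $1-\eps$. It gives $\sum_l\Pi_{ll}^{(1-\eps)/2}\le N^{6\eps}$ with high probability. So the set $\mathcal S=\{l:\Pi_{ll}\ge N^{-14\eps}\}$ satisfies $\sum_{l\notin\mathcal S}\Pi_{ll}\le1/2$, and therefore $\Pi\one_{\mathcal S}\Pi\ge\Pi/2$.

It follows that each $\bu\in\mathcal U$ can be written as $\Pi\mathbf w$, with $\mathbf w$ supported on $\mathcal S$ and $\|\mathbf w\|_2\le2$. If $\lambda$ is the eigenvalue of $\bu$, then $\mathsf r_{\eta_3}(\bH)\mathbf w=\mathsf r_{\eta_3}(\lambda)\bu$, up to an error of norm $O(N^{-10/s})$. Hence
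\[
\|\bu\|_t^t\lesssim1+\eta_3^t\sum_{n=1}^P\sum_{l\in\mathcal S}\sum_j|G_{lj}(E_N+\iu n\eta_3)|^t .
\]
For $l\in\mathcal S$, we have $\Im G_{ll}(E_N+\iu n\eta_3)\gtrsim\Pi_{ll}\eta_3/\eta_4^2\ge N^{1-C\eps}$. Use this to insert the factor $|G_{ll}|^{\theta-t}$ with $\theta=1-\eps$. Proposition \ref{p:fm} then bounds the triple sum by $N^{t+C\eps}$ with high probability. This proves \eqref{e:ut}.

\emph{Step 2.} Let $\mathsf r=\mathsf r_{\eta_2}$ and $z_n=E_N+\iu n\eta_2$. For $|w-E_N|\le\eta_2/2$, a partial fraction expansion gives
\[
\frac1{y-w}=\frac{\mathsf r(y)}{\mathsf r(w)(y-w)}+\sum_{n=1}^P\frac{c_n(w)}{y-z_n}.
\]
The functions $c_n$ and $1/\mathsf r$ are holomorphic and bounded on this disc. Hence $c_n(E_N)-c_n(z)=O(N^{-\eps})$. Subtracting the identities for $w=E_N$ and $w=z$, we obtain
\[
\mathbf v=\sum_{n=1}^PO(N^{-\eps})\,\bG(z_n)\be_1+\sum_{\bu\in\mathcal U}O(N^{1+\eps})\,u(1)\bu+\mathbf v',\qquad \|\mathbf v'\|_2\lesssim N^{-9/s}.
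\]

The vector $\mathbf v'$ is negligible. So is the first sum, because $\fm(\bG(z_n)\be_1)$ and $\|\bG(z_n)\be_1\|_t$ are tight by Propositions \ref{p:tail}(1) and \ref{p:fm}. Call the second sum $\mathbf v''$. By \eqref{e:ut} and exchangeability, $\sum_{\bu\in\mathcal U}|u(1)|^t\le N^{-1+C\eps}$ with high probability. Hence $\|\mathbf v''\|_t\le N^{1-1/t+C\eps}$. By H\"older's inequality,
\[
\fm(\mathbf v'')^{1/p}\le N^{1/s-1/t}\|\mathbf v''\|_t\le N^{1+1/s-2/t+C\eps}.
\]
Since $s<1$, both bounds tend to zero when $t$ is close to $s$ and $\eps$ is small. \qed

\section{Scaling limit}\label{s:limit}

In this section we prove Proposition \ref{p:limit}.

\subsection{The cavity equation}

By Propositions \ref{p:fm}, \ref{p:law}, and \ref{p:tail}(1), the array $(G_{ii},\|\bG\be_i\|_2^2,N^{1/s}G_{ij})$ is tight. Let $(R_i,D_i,\Psi_{ij})_{i\ne j\in\mathbb N}$ be any subsequential limit. It is symmetric and exchangeable. It is real by Proposition \ref{p:real}.

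Given $\bH^{(1)}$, the entry $G_{11}$ has asymptotically the law of $R$, by Lemma \ref{l:row}. The other diagonal entries are asymptotically functions of $\bH^{(1)}$, by Lemma \ref{l:del}. So the $R_i$ are independent copies of $R$. Fatou's lemma gives $\E\Theta(\Psi_{12})<\infty$ and $\E D_1^{t/2}<\infty$. It also gives, for all $M>0$,
\begin{equation}\label{e:fatou}
\E\Big[\omega(R_1)\Theta\Big(\frac{\Psi_{12}}{M|R_1|^{1/2}}\Big)\Big]\le c_*I(\Theta)M^{-s},\qquad \E\big[|R_1|^{(\alpha-t)/2}D_1^{t/2}\big]<\infty .
\end{equation}

Let $\mathcal G$ be the $\sigma$-algebra generated by the part of the array with even indices. For odd $i$, consider the row $(R_i,D_i,\bm\Psi_i)$, where $\bm\Psi_i=(\Psi_{ij})_{j\text{ even}}$. By de Finetti's theorem these rows have a directing measure $\mu$. Each finite-dimensional marginal of $\mu$ is also the limiting empirical law of the even rows. So $\mu$ is $\mathcal G$-measurable, and given $\mathcal G$ the odd rows are independent with law $\mu$. The first marginal of $\mu$ is almost surely the law of $R$.

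\begin{lem}\label{l:cav}
Almost surely, $\mu$ has the following property. Let $(R^k,D^k,\bm\Psi^k)$ be independent with law $\mu$. Let $\{h_k\}$ be an independent Poisson process with intensity $\frac\alpha2|x|^{-1-\alpha}dx$. Then the triple
\begin{equation}\label{e:cav}
R'=-\Big(E+\sum_kh_k^2R^k\Big)^{-1},\qquad D'=R'^2\Big(1+\sum_kh_k^2D^k\Big),\qquad \bm\Psi'=-R'\sum_kh_k\bm\Psi^k
\end{equation}
also has law $\mu$.
\end{lem}

\begin{proof}
Apply \eqref{e:schur} with $i=1$, jointly with finitely many entries with even indices. By Lemma \ref{l:del}, the array of $\bG'=\bG^{(1)}$ has the same limit as that of $\bG$. The entries $h_k$ of the first row with $|h_k|>\delta$ converge to the Poisson points of that size. They sit at uniformly random positions, independent of $\bG'$.

It remains to discard the other terms, on the event that $\bH^{(1)}$ is good. Let $\bh_\delta$ consist of the entries with $|h_k|\le\delta$. For fixed $j$, subadditivity and Proposition \ref{p:tail}(1) give
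\[
\E\,\Theta\Big(N^{1/s}\sum_{k\ne j}(\bh_\delta)_kG'_{kj}\Big)\lesssim\delta^{p-\alpha}.
\]
The term $k=j$ vanishes in the limit, since $s>\alpha$. Similarly, Proposition \ref{p:fm} gives $\E\|\bG'\bh_\delta\|_2^t\lesssim\delta^{t-\alpha}$. The cross terms in $\|\bG'\bh\|_2^2$ between large entries involve $\Im G'_{kl}/\eta$, which tends to zero. The quadratic form $\bh^{\mathsf T}\bG'\bh$ is treated as in Lemma \ref{l:row}(1), and its small diagonal terms have $\beta$-th moment $O(\delta^{2\beta-\alpha})$. Letting $N\to\infty$ and then $\delta\to0$ shows that \eqref{e:cav} and an odd row have the same conditional law given $\mathcal G$.
\end{proof}

\subsection{Solving the cavity equation}

\begin{lem}\label{l:solve}
For each finitely supported real vector $\bm\theta$, there is a $\mathcal G$-measurable $\cW(\bm\theta)\ge0$ with finite mean such that, almost surely,
\begin{equation}\label{e:solve}
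\int f(R,D)e^{\iu y\bm\theta\cdot\bm\Psi}d\mu=\E\big[f(R,D)e^{-|y|^s\cW(\bm\theta)W}\big]
\end{equation}
for all real $y$ and bounded continuous $f$. On the right, the expectation is only over the variables of Definition \ref{d:W}.
\end{lem}

\begin{proof}
Iterate \eqref{e:cav} $n$ times. This builds $n$ generations of the tree, with independent samples from $\mu$ at depth $n$. We use the notation $\sigma_v$, $\phi_v$, $B_v$, $\mathcal H_n$, and $\P_\sigma$ of Appendix \ref{s:tree}. Let $\mu_\sigma=a_\sigma^{-1}R_\sigma^{\alpha/2}\mu$, and let $\psi=\bm\theta\cdot\bm\Psi|R|^{-1/2}$. At the root,
\[
\bm\theta\cdot\bm\Psi=\sum_{|v|=n}\pm B_v\psi_v .
\]
Given $\mathcal H_n$, the signs are independent and uniform, and the samples at depth $n$ are independent with laws $\mu_{\sigma_v}$. Hence $\chi_\sigma(y)=\int\cos(y\psi)\,d\mu_\sigma$ satisfies
\[
\chi_\sigma(y)=\E_\sigma\prod_{|v|=1}\chi_{\sigma_v}(y\phi_v).
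\]

Set $\Xi(\sigma,\tau)=e_\sigma^{-1}e^{s\tau}(1-\chi_\sigma(e^{-\tau}))$. For numbers in $[-1,1]$, we have $1-\prod\chi_k\le\sum(1-\chi_k)$. Therefore $\Xi\le\mathsf P\Xi$, where
\[
\mathsf Pf(\sigma,\tau)=e_\sigma^{-1}\,\E_\sigma\sum_{|v|=1}\phi_v^se_{\sigma_v}f(\sigma_v,\tau-\log\phi_v).
\]
By Lemma \ref{l:tree}, $\mathsf P$ is the transition operator of a Markov random walk whose increments have densities.

Since $1-\cos y\lesssim\Theta(y)$, \eqref{e:fatou} shows that the mean of $\Xi(\sigma,\tau)$ over the randomness of $\mu$ is bounded uniformly in $(\sigma,\tau)$. So $\mathsf P^n\Xi$ increases to a $\mathsf P$-harmonic function $\Xi_\infty$ with uniformly bounded mean. Bounded $\mathsf P$-harmonic functions are constant, by the Choquet--Deny theorem for the walk observed at its visits to the state $+$. Apply this to the mean of $\Xi_\infty$ on an arbitrary event of $\mathcal G$. Together with Fubini's theorem, it shows that almost surely $\Xi_\infty$ is constant almost everywhere. By harmonicity it is then constant everywhere. Call this constant $\cW=\cW(\bm\theta)$.

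Now fix $\mu$. We have $0\le\Xi\le\cW$, and $\mathsf P^n(\cW-\Xi)\to0$ pointwise. For $y>0$,
\[
\sum_{|v|=n}\big(1-\chi_{\sigma_v}(yB_v)\big)=y^s\cW\sum_{|v|=n}B_v^se_{\sigma_v}-y^s\sum_{|v|=n}B_v^se_{\sigma_v}(\cW-\Xi)\big(\sigma_v,-\log(yB_v)\big).
\]
The first term on the right converges to $y^s\cW W$. The second has mean tending to zero. This follows by conditioning on the first generation and using dominated convergence, since $\E\sum_{|v|=1}B_v^s<\infty$. Also $\max_{|v|=n}B_v\to0$ in probability, by Lemma \ref{l:tree}. So the conditional characteristic function $\prod_{|v|=n}\chi_{\sigma_v}(yB_v)$ tends to $e^{-y^s\cW W}$.

Finally, the value of $R$ at the root is $\mathcal H_n$-measurable. The value of $D$ differs from the $\mathcal H_n$-measurable sum $\sum_{|v|<n}A_v^2$ by $\sum_{|v|=n}B_v^2D_v/|R_v|$. By \eqref{e:fatou} and Lemma \ref{l:tree}, this remainder has $\frac t2$-th moment $O(\lambda(t)^n)$, with a constant depending on $\mu$. Letting $n\to\infty$ proves \eqref{e:solve}.
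\end{proof}

Since $\E W=1$, \eqref{e:solve} gives
\begin{equation}\label{e:Wlim}
\cW(\bm\theta)=\lim_{y\downarrow0}y^{-s}\int\big(1-\cos(y\bm\theta\cdot\bm\Psi)\big)d\mu .
\end{equation}
For any index $i$, define $\cW_i$ as the corresponding limit for the empirical law of $(\Psi_{ki})_{k\ne i}$. The $\cW_i$ are exchangeable and integrable, and $\cW_j=\cW(\be_j)$ for even $j$.

\begin{lem}\label{l:add}
Almost surely, $\cW(\bm\theta)=\sum_j|\theta_j|^s\cW_j$.
\end{lem}

\begin{proof}
Let $\langle y\rangle=\min\{1,|y|\}$. The addition formula for the cosine gives
\[
\Big|1-\cos\sum_jy_j-\sum_j(1-\cos y_j)\Big|\lesssim\sum_{j\ne j'}\langle y_j\rangle\langle y_{j'}\rangle .
\]
By \eqref{e:Wlim} and Fatou's lemma, it suffices to show that $\E[\langle y\Psi_{12}\rangle\langle y\Psi_{14}\rangle]=o(y^s)$. By symmetry and exchangeability, this expectation equals
\[
\E\big[\langle y\Psi_{12}\rangle\langle y\Psi_{32}\rangle\big]=\E\Big[\Big(\int\langle y\Psi_2\rangle\,d\mu\Big)^2\Big]\lesssim\E\min\{1,y^s\cW_2\}^2 .
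\]
The last bound uses \eqref{e:solve} and $\E\langle yZ_1\rangle\lesssim|y|^s$. The right side is $o(y^s)$, because $\E\cW_2<\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{p:limit}}

By Lemmas \ref{l:solve} and \ref{l:add}, the conditional law of the first row given $\mathcal G$ is that of
\[
\Big(R,D,\big((W\cW_j)^{1/s}Z_j\big)_{j\text{ even}}\Big).
\]
Let $\fc$ be the limit of the averages of the $\cW_j$; for now it is a random variable. We can compute $\cW_1$ from this row, since $\Psi_{j1}=\Psi_{1j}$. By the law of large numbers, the empirical mean of $\cos(y\Psi_{1j})$ over even $j$ has the same limit as that of $e^{-y^sW\cW_j}$. Letting $y\downarrow0$ gives $\cW_1=\fc W$.

By exchangeability, the same description holds for the $m$-th row given the previous ones and $\fc$. Induction on $m$ shows that the limit array has the law of
\[
\big(R_i,D_i,(\fc W_iW_j)^{1/s}Z_{ij}\big),
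\]
with $\fc$ independent of the other variables. Moreover, $\fc$ is a measurable function of $(\Psi_{kl})_{k,l\ge3}$.

It remains to identify $\fc$. The density of $|Z_1|$ is bounded by $Cy^{-1-s}$, and it is asymptotic to $\gamma_sy^{-1-s}$ for some $\gamma_s>0$. Set
\[
m_1=\E\big[\omega(R)|R|^{-s/2}W\big]=\sum_\sigma a_\sigma V_s(\sigma)e_\sigma .
\]
Let $f$ and $g$ be as in Proposition \ref{p:tail}(2), or let $f=\Theta$ and $g=1$. Dominated convergence gives, in the limit array,
\[
\lim_{M\to\infty}M^s\,\E\Big[g\,\omega(R_1)f\Big(\frac{|\Psi_{12}|}{M|R_1|^{1/2}}\Big)\Big]=\gamma_sm_1I(f)\,\E[g\,\fc].
\]
So \eqref{e:fatou} gives $\gamma_sm_1\E\fc\le c_*$. Proposition \ref{p:tail}(2), whose integrand is uniformly integrable, gives $\gamma_sm_1\E[g\,\fc]\ge c_*\E g$ for every $g$. Hence $\gamma_sm_1\fc\ge c_*$ almost surely. Together these bounds show that
\[
\fc=\frac{c_*}{\gamma_sm_1}=\frac{m_0}{\gamma_sm_1|\lambda'(s)|}
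\]
almost surely. This is a positive constant that depends only on $\alpha$ and $E$, and not on the subsequence. \qed

\appendix

\section{The branching random walk}\label{s:tree}

On the tree of Section \ref{s:results}, set $y_w=h_w^2R_w$ and $\sigma_w=\sgn R_w$. Let $\mathcal H_n$ be the $\sigma$-algebra generated by $(y_w)_{1\le|w|\le n}$. Then $R_v$ is $\mathcal H_n$-measurable for $|v|<n$. Write $w_-$ for the parent of $w$, and define
\[
\phi_v=\prod_w|y_wR_{w_-}|^{1/2},\qquad B_v=|R_\varnothing|^{1/2}\phi_v=A_v|R_v|^{-1/2},
\]
with the product as in Definition \ref{d:W}. Let $\P_\sigma$ be the law of the tree weighted by $a_\sigma^{-1}(R_\varnothing)_\sigma^{\alpha/2}$.

By the mapping theorem for Poisson processes, the values $y_w$ at the children of the root form a Poisson process with intensity $\frac\alpha2a_{\sgn y}|y|^{-1-\alpha/2}dy$. Given these values, the signs of the $h_w$ are independent and uniform, and the subtrees are independent with laws $\P_{\sigma_w}$. The same holds when the subtrees carry further marks, as in Section \ref{s:limit}. Weighting by a function of $R_\varnothing$ changes only the law of the first generation. So under $\P_\sigma$, the pairs $(\sigma_v,\log\phi_v)$ form a two-type branching random walk.

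\begin{lem}\label{l:tree}
We have $a_->a_+>0$. For $t\in(\alpha,1)$ and $n\ge1$,
\begin{equation}\label{e:mean}
\E_\sigma\sum_{|v|=1}\phi_v^t\one\{\sigma_v=\sigma'\}=\frac{a_{\sigma'}}{a_\sigma}\sK_{\sigma'\sigma}(t),\qquad \E\sum_{|v|=n}B_v^t\lesssim\lambda(t)^n .
\end{equation}
The limit defining $W$ exists almost surely and in $L^1$, and $\E_\sigma[|R|^{-s/2}W]=e_\sigma$. Almost surely $W>0$ and $D<\infty$.
\end{lem}

\begin{proof}
Recall that $a_\pm=\E R_\pm^{\alpha/2}$. If $a_-=0$, then $X\ge E>0$, which forces $a_->0$. So $a_->0$. Then $X$ is negative with positive probability, and so $a_+>0$. If $a_+\ge a_-$, then $X$ is the sum of a symmetric unimodal variable and an independent positive one. This gives $a_->a_+$, a contradiction.

The first identity in \eqref{e:mean} is the Mecke formula combined with \eqref{e:K}. The Mecke formula also gives
\[
\E\sum_{|v|=1}B_v^t\lesssim\E\int_{\mathbb R}|y|^{(t-\alpha)/2-1}|X+y|^{-t}dy\lesssim\E|X|^{-(t+\alpha)/2}<\infty .
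\]
The second bound in \eqref{e:mean} follows by the branching property. Taking $t>s$ gives $\E D^{t/2}<\infty$.

By \eqref{e:mean} and the choice of $e_\pm$, the sum $\mathsf M_n=\sum_{|v|=n}\phi_v^se_{\sigma_v}$ is a martingale under $\P_\sigma$. It is an additive martingale in the sense of Biggins \cite{Big}. Fix $r\in(1,2)$ with $rs<1$, and let $\gamma=(\alpha+rs)/2\in(\alpha,1)$. Then
\[
\E_\sigma\mathsf M_1^r\lesssim\E\Big[|X|^{-\gamma}\Big(\sum_w|y_w|^{s/2}\Big)^r\Big],\qquad X=E+\sum_wy_w .
\]
The sum over points with $|y_w|\le1$ has all moments, so its contribution is finite by H\"older's inequality. The number of remaining points also has all moments. By the Mecke formula, their contribution is finite because
\[
\sup_{x\in\mathbb R}\int_{|y|>1}|y|^{\gamma-\alpha-1}|x+y|^{-\gamma}dy<\infty .
\]
The von Bahr--Esseen inequality now gives $\E_\sigma|\mathsf M_{n+1}-\mathsf M_n|^r\lesssim\lambda(rs)^n$, and $\lambda(rs)<1$. So $\mathsf M_n$ converges almost surely and in $L^r$, to a limit with mean $e_\sigma$. Conditioning on the first generation gives the claims about convergence under $\P$.

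Finally, the root has infinitely many children of each type. Given $\mathcal H_1$, their martingale limits are independent, and each is positive with probability bounded below. Hence $W>0$ almost surely.
\end{proof}

\end{document}
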